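\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vc}{\bm{c}}
\newcommand{\ve}{\bm{e}}
\newcommand{\vs}{\bm{s}}
\newcommand{\vv}{\bm{v}}
\newcommand{\vw}{\bm{w}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vy}{\bm{y}}
\newcommand{\vz}{\bm{z}}
\newcommand{\vU}{\bm{U}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\BCH}{BCH}

\begin{document}

\title{BCH Codes of Every Constant Rate Correct\\ $N/\log\log N$ Random Errors in Subexponential Time}
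\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the complexity of decoding doubly transitive binary codes on the binary symmetric channel. A BCH code of length $N$ and constant rate corrects a constant fraction of random errors under maximum-likelihood decoding, but its algebraic decoders stop at $O(N/\log N)$ errors. We show that, for every rate below one and every $\gamma>0$, a decoder running in time $2^{N^\gamma}$ corrects $\Omega(N/\log\log N)$ random errors. At a small constant crossover probability $p$, it has bit-error probability $e^{-\Omega(1/p)}$. For an explicit doubly transitive family of Reed--Muller subcodes, with rates arbitrarily close to one, it corrects a constant fraction of errors with vanishing block-error probability. These results rest on a general theorem: if the product of a code with a Reed--Solomon code of dimension $N/d$ has rate bounded away from one, then noisy codewords can be told from random words in time $2^{O(d)}N^{O(1)}$. An area theorem and the symmetry of the code turn this test into a decoder.
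\end{abstract}

\begin{IEEEkeywords}
area theorem, BCH codes, decoding complexity, doubly transitive codes, power decoding, Reed--Muller codes.
\end{IEEEkeywords}

\section{Introduction}

BCH codes were discovered around 1960, a few years after Reed--Muller (RM) codes. Both families are doubly transitive, and over the last decade this symmetry has been turned into coding theorems. Both achieve capacity on the erasure channel~\cite{KKMPSU}, and both correct a constant fraction of errors on the binary symmetric channel (BSC)~\cite{HSS}. Reeves and Pfister~\cite{RP} proved that RM codes have vanishing bit-error probability below capacity on every binary memoryless symmetric (BMS) channel. Abbe and Sandon~\cite{AS} proved the same for block error. These theorems concern optimal decoding. Reviewing the results on RM codes in 2026, Abbe, Sandon, and Sprumont~\cite{ASS} wrote:
\begin{quote}
The most natural next challenge is then to understand whether or not they can be decoded efficiently.
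\end{quote}

We take up this question for BCH codes and for a family of RM subcodes. A BCH code of length $N$ and constant rate is designed to correct $t=\Theta(N/\log N)$ errors~\cite{Ber72}, and the Berlekamp--Massey algorithm does so in polynomial time~\cite{Mas}. To our knowledge, no algorithm with running time $2^{N^{0.99}}$ was known to correct more than $O(N/\log N)$ random errors. Our main result replaces $\log N$ by $\log\log N$.

\begin{thm}\label{thm:bch}
Fix $R<1$ and $\gamma>0$. There is a constant $\beta>0$ such that, for all large $N=2^m$, every extended primitive narrow-sense binary BCH code of length $N$ and rate at most $R$ can be decoded on the $\mathrm{BSC}(p)$ in time $2^{N^\gamma}$ with the following guarantees.
\begin{enumerate}[(a)]
\item If $(\ln N)^{-1/3}\le p\le\beta$, then each bit has error probability at most $e^{-\beta/p}$.
\item If $p\le\beta/(2\ln\ln N)$, then the block-error probability is $O(1/\log N)$.
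\end{enumerate}
\end{thm}

For codes that also have a nesting property like the one in~\cite{RP}, the method gives exact decoding at constant noise.

\begin{thm}\label{thm:window}
Fix $R<1$ and $\gamma>0$. There are a constant $p_0>0$ and an explicit sequence of doubly transitive binary linear codes, of length $N=2^m$ and rate at least $R$, that can be decoded on the $\mathrm{BSC}(p)$, for $p\le p_0$, in time $2^{N^\gamma}$ with block-error probability $2^{-\Omega(\sqrt m)}$.
\end{thm}

These theorems do not give efficient decoding up to capacity. The running time is not polynomial, and the constants $\beta$ and $p_0$ are very small. Part (b) of Theorem~\ref{thm:bch} still needs $p\to0$, and we obtain nothing new for the full RM codes.

Several earlier methods decode beyond the designed distance. List decoding reaches the Johnson radius~\cite{GS,Wu}, which for these BCH codes is $(1+o(1))t$. Error-locating pairs~\cite{Pel,DK} exploit patterns among the zeros of a cyclic code, such as those of~\cite{HT}, and their powers are studied in~\cite{CP}. The recent list decoder that reaches capacity for Reed--Solomon codes~\cite{BCPZZ} works over prime fields. Moreover, the Reed--Solomon code from which a constant-rate BCH code is defined has only $O(N/\log N)$ parity checks. Kopparty~\cite{Kop} decodes dual BCH codes of vanishing rate from a constant fraction of errors. For constant-rate RM codes, the polynomial-time decoder of~\cite{SSV} handles $N^{1-\Omega(1)}$ random errors. Tensor products of RM codes achieve capacity with fast decoders~\cite{ASS}, but they give up double transitivity.

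\subsection{Primary Contributions and Overview}

The classical way to locate errors is to multiply the received word by an unknown polynomial of degree $u$ that vanishes on them. This needs two things. The product of the code with all such polynomials must remain a proper code, and $u$ must be at least the number of errors. Our main tool, Theorem~\ref{thm:main}, allows $u$ to be far smaller than the number of errors, at a cost of $2^{O(N/u)}$ in time. Its output is a \emph{pseudo-distance}: a Lipschitz lower bound on the distance to the code that is $\Omega(N)$ for a random word.

The pseudo-distance is defined by a vector-valued form of the power decoding equations of~\cite{SSB,Ros}. These equations have many spurious solutions, and we make no attempt to classify them. Instead, we draw many random words and place the equations for all their linear combinations in one larger system. If random words had small pseudo-distance, that system would have too many solutions. To count them, we replace the constraints, one position at a time, by stronger ones for which the count reduces to linear algebra. This step is modeled on Samorodnitsky's coordinatewise comparison of noise with erasures~\cite{Sam}.

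The passage from a pseudo-distance to a decoder follows the two steps of~\cite{RP}, an area theorem and a variance bound. Here they are applied to a function that can be computed. The averaging over symmetric images of a weak estimate, and the bound on its variance, come from the camellia boosting of~\cite{AS2}. Hypercontractivity was used to sharpen such arguments in~\cite{PR}.

The argument is organized as follows.
\begin{itemize}
\item Lemma~\ref{lem:alternant} shows that BCH codes admit $u=N^{1-\gamma}$, although their designed distance is $o(N)$.
\item Lemma~\ref{lem:basic} constructs the pseudo-distance.
\item Lemmas~\ref{lem:many}, \ref{lem:compare}, and~\ref{lem:hard} bound the number of solutions from below and above. Together they prove Theorem~\ref{thm:main}.
\item Lemma~\ref{lem:area} is the area theorem. It gives a bit estimate with a constant advantage.
\item Theorem~\ref{thm:boost} amplifies this advantage for any doubly transitive code.
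\end{itemize}

\subsection{Other Consequences}

\begin{itemize}
\item The pseudo-distance needs no symmetry. Consider any binary alternant or Goppa code of rate at most $R<1$ whose locators are known and lie in a field of size $N^{O(1)}$. Apply Lemma~\ref{lem:alternant} with $k=\lceil\frac\gamma2\log_2N\rceil$, and then Theorem~\ref{thm:main}. This gives a constant $a>0$ and a test, running in time $2^{N^\gamma}$, that accepts every word within distance $aN/2$ of the code. By the bounded differences inequality, it accepts a uniform word with probability at most $e^{-a^2N/2}$.
\item Theorems~\ref{thm:bch} and~\ref{thm:window} apply to any BMS channel whose hard decisions have crossover probability $p$.
\end{itemize}

\subsection{Open Problems}

\paragraph{Constant Noise}
Can the block-error probability for BCH codes be made to vanish at constant $p$? Our first stage leaves a fraction $e^{-\beta/p}$ of errors. We cannot run it again, because these errors need not be independent.

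\paragraph{RM Codes and Capacity}
For an RM code of constant rate, Theorem~\ref{thm:main} applies with $u=2^{\Theta(\sqrt m)}$. The resulting running time is already available from nesting. Can any constant fraction of errors be corrected in time $2^{N^{0.99}}$? Can either family be decoded up to capacity in that time?

\subsection{Notation}

We write $[N]=\{0,\ldots,N-1\}$, and $\F$ is a finite field of characteristic two. Vectors are in boldface and are multiplied coordinatewise. For a polynomial $g$, the vector $g(\vz)$ has entries $g(z_i)$. The Hamming weight of $\vy$ is $|\vy|$, and $\cC_I$ is the restriction of a code $\cC$ to the positions in $I$. The degree of a rational function is that of its numerator minus that of its denominator, and $\deg0=-\infty$. We write $\|X\|_s=(\E|X|^s)^{1/s}$. Decoders are randomized and know $p$. All error bounds hold for every transmitted codeword.

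\section{BCH Codes and Window Codes}

\subsection{Background}

Let $\vx,\vv\in\F_{2^m}^N$, where the \emph{locators} $x_i$ are distinct and the $v_i$ are nonzero. The binary \emph{alternant code} of order $s$ consists of the binary vectors orthogonal to $\vv\vx^j$ for $0\le j<s$. Goppa codes are of this form. The extended primitive narrow-sense code $\BCH(t,m)$ is the case where $\vx$ lists the whole field, $\vv$ is all ones, and $s=2t+1$. For this code we index positions by field elements $\alpha$.

The following facts can be found in~\cite{MS}. The code $\BCH(t,m)$ has redundancy at most $mt+1$, and any $t$ errors can be corrected in polynomial time. It is invariant under the doubly transitive group of affine maps $\alpha\mapsto a\alpha+a'$ with $a\ne0$. Finally, if a subspace $H\subseteq\F_{2^m}^N$ is closed under coordinatewise squaring, then the binary vectors orthogonal to $H$ form a code of dimension $N-\dim H$.

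The codes in Theorem~\ref{thm:window} are the following.

\begin{defn}[Window Codes]\label{def:window}
Fix $\gamma\in(0,\frac12]$ and $b\ge1$. Let $N=2^m$, $L=\lfloor\gamma m\rfloor$, and $\omega=\lfloor L/2-b\sqrt L\rfloor$. Arrange the $m$ binary digits of an integer $j\in[N]$ on a circle. Let $\cJ$ be the set of $j$ for which some $L$ consecutive digits contain at most $\omega$ ones. The window code is
\[
\cW=\Big\{\vc\in\BCH(\lfloor N/m^2\rfloor,m):\ \sum_\alpha c_\alpha\alpha^j=0\text{ for all }j\in\cJ\Big\}.
\]
\end{defn}

The set $\cJ$ contains every $j$ with at most $m\omega/L$ ones. Hence $\cW$ lies in an RM code of order $m/2+O(\sqrt m)$.

\subsection{New Observations}

Fix a vector $\vz\in\F^N$ with distinct entries. For a binary code or a subspace $\cC\subseteq\F^N$, define
\[
\cC^{(u)}=\mathrm{span}_{\F}\{\vz^j\vc:\ \vc\in\cC,\ 0\le j\le u\}.
\]
This is the product of $\cC$ with a Reed--Solomon code of dimension $u+1$. The next lemma shows that a suitable Frobenius power of the locators makes this product miss a constant fraction of the space.

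\begin{lem}\label{lem:alternant}
Let $\cC$ be an alternant code over $\F_{2^m}$ of length $N$ and rate at most $R$. Let $1\le k\le m$ and $0<\delta\le(1-R)/(2\lceil m/k\rceil)$. For $\vz=\vx^{2^k}$ and $u=\lfloor\delta N/(k2^{k+1})\rfloor$, we have $\dim\cC^{(2u)}\le(1-\delta)N$.
\end{lem}

\begin{proof}
Let $H_l$ be the span of the vectors $(\vv\vx^j)^{2^l}$ with $0\le j<s$. Each $H_l$ is orthogonal to $\cC$. Squaring preserves dimensions and maps $H_l$ onto $H_{l+1}$, with indices modulo $m$. Hence the sum of all $m$ spaces has dimension at least $(1-R)N$. This sum is generated by $\lceil m/k\rceil$ images of $H_0+\cdots+H_{k-1}$, so the latter has dimension at least $2\delta N$.

Discard its generators with $j\ge s-2^{k+1}u$. There are at most $k2^{k+1}u\le\delta N$ of them. For each remaining generator and each $0\le j'\le2u$,
\[
\vz^{j'}(\vv\vx^j)^{2^l}=\big(\vv\vx^{\,j+2^{k-l}j'}\big)^{2^l}\in H_l .
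\]
Thus the remaining generators are orthogonal to $\cC^{(2u)}$, and they span a space of dimension at least $\delta N$.
\end{proof}

Window codes have the same property even after all but a vanishing fraction of the positions are punctured.

\begin{lem}\label{lem:window}
The code $\cW$ is invariant under the affine group and has rate at least $1-2\lceil m/L\rceil/b^2-o(1)$. Let $I\subseteq\F_{2^m}$ be an $\F_2$-subspace of codimension $k=\lfloor\sqrt L\rfloor$, let $\vz=(\alpha)_{\alpha\in I}$, and let $u=2^{m-L-2}$. There is a constant $\delta=\delta(b)>0$ such that $\dim(\cW_I)^{(2u)}\le(1-\delta)|I|$ for all large $m$.
\end{lem}

The proof is in Section~\ref{sec:proofs}.

\section{Background}

\subsection{Reduced Bases}\label{sec:reduced}

Give the coordinates of $\F[Z]^\nu$ integer weights $\kappa_1,\ldots,\kappa_\nu$, and define $\deg\vv=\max_j(\deg v_j-\kappa_j)$. Every submodule of rank $\nu$ has a \emph{reduced basis} $\vv_1,\ldots,\vv_\nu$~\cite{For}. This means that, with $d_k=\deg\vv_k$, the matrix with entries $Z^{-\kappa_j-d_k}v_{k,j}$ has a determinant of degree $0$. Its entries have degree at most $0$, so the same holds for its inverse. Therefore the dual basis $\xi_k=\sum_j\xi_{k,j}X_j$, which consists of the linear forms over $\F(Z)$ with $\xi_k(\vv_l)=\mathbf 1_{k=l}$, satisfies
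\begin{equation}\label{eq:dual}
\deg\xi_{k,j}\le-d_k-\kappa_j .
\end{equation}

\subsection{Fourier Expansions and Hypercontractivity}

A real function $F$ of independent Bernoulli$(p)$ bits $e_j$ has an orthonormal expansion $F=\sum_S\hat F(S)\prod_{j\in S}\chi_j$, where $\chi_j=(e_j-p)/\sqrt{p(1-p)}$. Its \emph{level-$k$ weight} is $\sum_{|S|=k}\hat F(S)^2$. We use two standard inequalities~\cite[Sec.~3]{MOO}, \cite[Chs.~10--11]{OD}. Let $s>2$, and let $P$ be a multilinear polynomial of degree at most $k$ in independent variables of mean $0$ and variance $1$. Then
\begin{alignat}{2}
\|P\|_s&\le s^{k/2}\|P\|_2&&\quad\text{if the variables are Gaussian,}\label{eq:hyp1}\\
\|P\|_s&\le(2B\sqrt s)^k\|P\|_2&&\quad\text{if each variable has $s$-norm at most $B$.}\label{eq:hyp2}
\end{alignat}

\section{Preliminary Results}

\subsection{Pseudo-Distances}

\begin{defn}
A function $\Delta\colon\F_2^N\to[0,N]$ is a \emph{pseudo-distance with margin $a$} for a linear code $\cC\subseteq\F_2^N$ if
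\begin{enumerate}[(P1)]
\item $\Delta(\bm0)=0$, and $\Delta(\vy+\vc)=\Delta(\vy)$ for all $\vy$ and all $\vc\in\cC$;
\item $|\Delta(\vy)-\Delta(\vy')|\le|\vy+\vy'|$ for all $\vy,\vy'$;
\item $\E\,\Delta(\vU)\ge aN$ when $\vU$ is uniform on $\F_2^N$.
\end{enumerate}
\end{defn}

The first two properties imply that $\Delta(\vy)$ is at most the distance from $\vy$ to $\cC$. In particular, $a\le1/2$.

\subsection{The Key Equations}

We first describe each codeword by a short vector of low-degree polynomials. The following lemma is a form of the Kronecker decomposition of a matrix pencil. Its proof is in Section~\ref{sec:proofs}.

\begin{lem}\label{lem:chains}
For $u\ge1$, the space $\cC^{(u)}$ has a basis $\{\vz^l\vw_j:1\le j\le n,\ 0\le l\le\kappa_j\}$ with $n\le3\lceil N/u\rceil$ and all $\kappa_j<u$. It can be found with $N^{O(1)}$ field operations.
\end{lem}

Introduce variables $Y_1,\ldots,Y_n$, and give $Y_j$ the weight $\kappa_j$. The weight $\wt(\mu)$ of a monomial $\mu$ is the sum of the weights of its factors. Put
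\[
h_i=\sum_{j=1}^nw_{j,i}Y_j,\qquad T_i=Z-z_i,\qquad r=24\lceil N/u\rceil .
\]
Every $\vc\in\cC$ then has the form $c_i=h_i(P(z_i))$, where $P=(P_1,\ldots,P_n)\in\F[Z]^n$ and $\deg P_j\le\kappa_j$.

\begin{defn}\label{def:key}
A \emph{solution of degree $\tau$} for $\vy\in\F_2^N$ is an $\F$-linear map $G$, from the polynomials in $Y_1,\ldots,Y_n$ of total degree at most $r$ to $\F[Z]$, such that
\begin{enumerate}[(K1)]
\item $\deg G(\mu)\le\tau+\wt(\mu)$ for every monomial $\mu$;
\item $T_i$ divides $G((h_i-y_i)Q)$ for every $i$ and every $Q$ of total degree less than $r$;
\item $G(1)\ne0$.
\end{enumerate}
Let $\Delta(\vy)$ be the least integer $\tau$ for which a solution exists.
\end{defn}

Such maps are always extended linearly to polynomials with coefficients in $\F[Z]$ or $\F(Z)$.

\begin{example}
Suppose $\vy=\vc+\ve$, where $\vc$ is described by $P$. Let $\Lambda=\prod_{i:e_i=1}T_i$ be the error locator. Then $G(Q)=\Lambda\,Q(P)$ is a solution of degree $|\ve|$. For $n=1$, the unknowns $\Lambda,\Lambda P,\Lambda P^2,\ldots$ are those of power decoding.
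\end{example}

\begin{lem}\label{lem:basic}
The function $\Delta$ satisfies (P1) and (P2). It can be computed with $2^{O(N/u)}N^{O(1)}$ field operations.
\end{lem}

\begin{proof}
By (K1) and (K3), every solution has $\tau\ge0$. The map $G(Q)=Q(0)$ shows that $\Delta(\bm0)=0$. If $\vy'$ differs from $\vy$ only at position $i$ and $G$ is a solution for $\vy$, then $T_iG$ is a solution for $\vy'$ of one higher degree. This gives (P2), and also $\Delta\le N$.

Let $\vc$ be described by $P$, and put $G'(Q)=G(Q(Y+P))$. Since $\deg P_j\le\kappa_j$, this preserves (K1), and $G'(1)=G(1)$. Modulo $T_i$, the substitution sends $h_i-y_i-c_i$ to $h_i-y_i$. So $G'$ is a solution for $\vy+\vc$ of the same degree. Exchanging $\vy$ and $\vy+\vc$ gives (P1).

For each $\tau\le N$, conditions (K1) and (K2) form a homogeneous linear system in at most $\binom{n+r}{r}(N+ru+1)$ unknowns. Gaussian elimination decides whether $G(1)$ vanishes on all its solutions.
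\end{proof}

\subsection{Random Words Are Independent of the Code}

Call $\vy^{(1)},\ldots,\vy^{(r)}\in\F_2^N$ \emph{$\sigma$-independent} if the only polynomials $g_1,\ldots,g_r\in\F[Z]$ of degree less than $\sigma$ with $\sum_kg_k(\vz)\vy^{(k)}\in\cC^{(2u)}$ are all zero.

\begin{lem}\label{lem:indep}
Suppose $\dim\cC^{(2u)}\le(1-\delta)N$, and let $\sigma\ge1$ be an integer with $8r\sigma\le\delta N$. Then $r$ independent uniform words are $\sigma$-independent with probability at least $1-e^{-r\sigma/2}$.
\end{lem}

The proof is in Section~\ref{sec:proofs}.

\section{Proof of Main Result}

\subsection{Random Words Have Large Pseudo-Distance}

\begin{thm}\label{thm:main}
For every $\delta\in(0,1)$ there are constants $a>0$ and $K$ with the following property. Let $\cC\subseteq\F_2^N$ be linear, let $\vz\in\F^N$ have distinct entries, and let $K\le u\le N/K$. If $\dim\cC^{(2u)}\le(1-\delta)N$, then $\Delta$ is a pseudo-distance for $\cC$ with margin $a$. It can be computed with $2^{O(N/u)}N^{O(1)}$ field operations.
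\end{thm}

By Lemma~\ref{lem:basic}, only (P3) remains to be proved. The objects introduced in this subsection appear in the analysis and not in the algorithm.

\subsubsection{The Joint System}

Fix binary words $\vy^{(1)},\ldots,\vy^{(r)}$. For $\vs\in\F_2^r$, let $\vy_{\vs}=\sum_ks_k\vy^{(k)}$. Add variables $S_1,\ldots,S_r$ of weight zero, write $X=(Y,S)$ for the list of all $n+r$ variables, and put
\[
\lambda_i=h_i-\sum_{k=1}^ry^{(k)}_iS_k .
\]
For $\ell\ge0$ and $\tau\in\mathbb Z$, let $A_{\ell,\tau}$ be the space of $\F$-linear maps $G$, from the homogeneous polynomials in $X$ of degree $\ell$ to $\F[Z]$, with $\deg G(\mu)\le\tau+\wt(\mu)$ for every monomial $\mu$. For $k\ge1$, consider the condition
\begin{equation}\tag{$i,k$}
T_i^k\text{ divides }G(\lambda_i^kQ)\quad\text{for every homogeneous $Q$ of degree }\ell-k .
\end{equation}
It is vacuous if $k>\ell$. We call position $i$ \emph{soft} if only $(i,1)$ is imposed, and \emph{hard} if $(i,k)$ is imposed for all $k$.

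Fix $\zeta,\theta\in(0,1)$ with $\eta:=\zeta\theta^{-u}\le1/2$. We measure a family $V$ of subspaces $V_{\ell,\tau}\subseteq A_{\ell,\tau}$ by
\[
\Phi(V)=(1-\theta)^2\sum_{\ell\ge0}\sum_{\tau\in\mathbb Z}\zeta^\ell\theta^\tau\dim V_{\ell,\tau}.
\]
The normalization is chosen so that, for every integer $d$,
\begin{equation}\label{eq:norm}
(1-\theta)^2\sum_{\tau\ge d}\theta^\tau(\tau-d+1)=\theta^d .
\end{equation}
In particular, $\Phi(A)=\sum_\mu\zeta^{\deg\mu}\theta^{-\wt(\mu)}\le(1-\eta)^{-n-r}$, so all the sums below converge. Let $\Phi_{\rm soft}$ and $\Phi_{\rm hard}$ be the values of $\Phi$ when all positions are soft and all positions are hard, respectively.

\begin{lem}\label{lem:many}
For every integer $\tau$,
\[
\Phi_{\rm soft}\ge\theta^\tau\sum_{\vs:\,\Delta(\vy_{\vs})\le\tau}\zeta^{|\vs|}.
\]
\end{lem}

\begin{proof}
Suppose $|\vs|=\ell$ and $G$ is a solution of degree $\tau$ for $\vy_{\vs}$. For homogeneous $Q$ of degree $\ell$, put $G_{\vs}(Q)=G(Q(Y,\vs))$. This is defined because $\ell\le r$. By (K1), it lies in $A_{\ell,\tau}$. Since $\F$ has characteristic two, setting $S=\vs$ turns $\lambda_i$ into $h_i-(\vy_{\vs})_i$. So (K2) gives condition $(i,1)$ for every $i$.

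If $\vs'$ also has weight $\ell$, then $G_{\vs}(\prod_kS_k^{s'_k})$ equals $G(1)\ne0$ when $\vs'=\vs$, and equals $0$ otherwise. Thus the maps $G_{\vs}$ of a given level $\ell$ are linearly independent over $\F[Z]$. For each $\tau'\ge\tau$, each of them contributes $\tau'-\tau+1$ dimensions to the soft subspace of $A_{\ell,\tau'}$, through its polynomial multiples. Now apply~\eqref{eq:norm}.
\end{proof}

\subsubsection{Soft Constraints Are Almost Hard}

The next lemma says that the two values of $\Phi$ agree to first order in $\eta$.

\begin{lem}\label{lem:compare}
We have $\Phi_{\rm hard}\ge\big(1-2(1-\theta)\eta^2\big)^N\,\Phi_{\rm soft}$.
\end{lem}

\begin{proof}
Suppose that every position is soft or hard, and that position $i$ is soft. Let $V$ be the resulting family. Let $V^\circ$ be obtained by dropping the condition at $i$, and let $V^k$ be obtained by imposing $(i,1),\ldots,(i,k)$. Thus $V^1=V$. Since $T_iV^\circ_{\ell,\tau}\subseteq V_{\ell,\tau+1}$, we have
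\begin{equation}\label{eq:drop}
\theta\,\Phi(V^\circ)\le\Phi(V).
\end{equation}

Let $2\le k\le\ell$ and $G\in V^{k-1}_{\ell,\tau}$. For homogeneous $Q$ of degree $\ell-k$, define
\[
G'(Q)=G(\lambda_i^kQ)/T_i^{k-1}.
\]
By $(i,k-1)$, the values of $G'$ are polynomials. Every variable has weight at most $u$, so $\deg G'(\mu)\le\tau+ku-1+\wt(\mu)$. The conditions at the other positions pass from $G$ to $G'$, because $T_i$ is coprime to every other $T_{i'}$. Hence $G\mapsto G'$ is a linear map into $V^\circ_{\ell-k,\tau+ku-1}$.

Condition $(i,k)$ holds exactly when $T_i$ divides all values of $G'$. This is the same as $G'\in T_iV^\circ_{\ell-k,\tau+ku-2}$. It follows that
\[
\dim V^{k-1}_{\ell,\tau}-\dim V^k_{\ell,\tau}\le\dim V^\circ_{\ell-k,\tau+ku-1}-\dim V^\circ_{\ell-k,\tau+ku-2}.
\]
For $\ell<k$, the left side is zero. Summing over $\ell$ and $\tau$ and using~\eqref{eq:drop} gives
\[
\Phi(V^{k-1})-\Phi(V^k)\le\zeta^k\theta^{1-ku}(1-\theta)\Phi(V^\circ)\le(1-\theta)\eta^k\,\Phi(V).
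\]
Since $\sum_{k\ge2}\eta^k\le2\eta^2$, making position $i$ hard multiplies $\Phi$ by at least $1-2(1-\theta)\eta^2$. We repeat this for all $N$ positions.
\end{proof}

\subsubsection{Counting Hard Solutions}

\begin{lem}\label{lem:hard}
If $1\le\sigma\le u$ and the words $\vy^{(k)}$ are $\sigma$-independent, then
\[
\Phi_{\rm hard}\le(1-\zeta)^{-n}(1-\zeta\theta^\sigma)^{-r}.
\]
\end{lem}

\begin{proof}
Consider the module
\[
\cM=\{\vv\in\F[Z]^{n+r}:\ T_i\text{ divides }\lambda_i(\vv)\text{ for all }i\},
\]
where each coordinate has the weight of the corresponding variable. It has rank $n+r$. Take a reduced basis, with degrees $d_k$ and dual basis $\xi_k$, as in Section~\ref{sec:reduced}.

By its definition, $\cM$ is the dual of the $\F[Z]$-module generated by the forms $X_j$ and $\lambda_i/T_i$. By double duality, each $\xi_k$ is an $\F[Z]$-linear combination of these forms. Suppose $G\in A_{\ell,\tau}$ satisfies all the hard conditions. Since the $T_i$ are pairwise coprime, $G$ sends any product of $\ell$ of these forms to a polynomial. Hence $G(\xi_{k_1}\cdots\xi_{k_\ell})$ is a polynomial. By~\eqref{eq:dual}, its degree is at most $\tau-d_{k_1}-\cdots-d_{k_\ell}$. These values, for $k_1\le\cdots\le k_\ell$, determine $G$. So~\eqref{eq:norm} gives
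\[
\Phi_{\rm hard}\le\sum_{\ell\ge0}\zeta^\ell\sum_{k_1\le\cdots\le k_\ell}\theta^{d_{k_1}+\cdots+d_{k_\ell}}=\prod_{k=1}^{n+r}(1-\zeta\theta^{d_k})^{-1}.
\]

It remains to bound the $d_k$. If $\vv\in\cM$ has degree less than $\sigma$, then
\[
\sum_{k=1}^rv_{n+k}(\vz)\,\vy^{(k)}=\sum_{j=1}^nv_j(\vz)\,\vw_j\in\cC^{(u+\sigma)}\subseteq\cC^{(2u)}.
\]
By $\sigma$-independence, the last $r$ coordinates of $\vv$ vanish. Thus at most $n$ of the $d_k$ are less than $\sigma$. If $\vv$ has negative degree, then the same identity is a relation among the basis vectors of Lemma~\ref{lem:chains}, and so $\vv=\bm0$. Thus all $d_k\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[
B=2^{768/\delta},\qquad\zeta=\frac{\delta}{600B^2},\qquad K=\max\Big\{\frac{384}\delta,\frac1\zeta\Big\},\qquad\sigma=\Big\lfloor\frac{\delta N}{8r}\Big\rfloor,\qquad\theta=2^{-1/\sigma}.
\]
Recall that $n\le r/8$ and $24N/u\le r\le48N/u$. Since $u\ge384/\delta$, we have $\sigma\ge1$, and therefore
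\[
\frac{\delta u}{768}\le\frac{\delta N}{16r}\le\sigma\le u .
\]
It follows that $\eta\le B\zeta\le1/2$. Also $1-\theta\le1/\sigma$ and $r\zeta\ge24$.

Let $\tau$ be a median of $\Delta(\vU)$ that is an integer. Choose the words $\vy^{(k)}$ independently and uniformly. Each $\vy_{\vs}$ with $\vs\ne\bm0$ is uniform, and $\Delta(\bm0)=0$. So the random variable
\[
W=(1+\zeta)^{-r}\sum_{\vs:\,\Delta(\vy_{\vs})\le\tau}\zeta^{|\vs|}\in[0,1]
\]
has mean at least $1/2$. Hence $W\ge1/4$ with probability at least $1/3$. By Lemma~\ref{lem:indep}, the words are $\sigma$-independent with probability greater than $2/3$. Fix a choice with both properties. Lemmas~\ref{lem:many}, \ref{lem:compare}, and~\ref{lem:hard} then give
\[
\frac14\,\theta^\tau(1+\zeta)^r\Big(1-\frac{2B^2\zeta^2}\sigma\Big)^N\le(1-\zeta)^{-r/8}(1-\zeta/2)^{-r}.
\]
Take logarithms, and use $N/\sigma\le16r/\delta$ and $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$. This yields
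\[
\frac{\tau\ln2}\sigma\ \ge\ r\Big(\zeta-\frac\zeta8-\frac\zeta2-3\zeta^2-\frac{64B^2\zeta^2}\delta\Big)-\ln4\ \ge\ \frac{r\zeta}4-\ln4\ \ge\ \frac{r\zeta}8 .
\]
Thus $\tau\ge\sigma r\zeta/8\ge\zeta\delta N/128$. Since $\E\,\Delta(\vU)\ge\tau/2$, property (P3) holds with $a=\zeta\delta/256$.
\end{proof}

\subsection{From a Pseudo-Distance to a Decoder via an Area Theorem}

In this subsection, $\cC\subseteq\F_2^N$ is any linear code with a doubly transitive group $\Gamma$ of automorphisms. We fix $I\subseteq[N]$, and we let $\Delta$ be any pseudo-distance with margin $a$ for $\cC_I$. For $v\in I$ and $\vy\in\F_2^I$, define
\[
D_v(\vy)=\Delta(\vy\text{ with $y_v$ set to }1)-\Delta(\vy\text{ with $y_v$ set to }0).
\]
This quantity does not depend on $y_v$, and it lies in $[-1,1]$ by (P2). By (P1),
\begin{equation}\label{eq:cov}
D_v(\vy+\vc)=(-1)^{c_v}D_v(\vy)\qquad\text{for all }\vc\in\cC_I .
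\end{equation}
So $D_v$ serves as an extrinsic estimate of $(-1)^{c_v}$.

\begin{lem}[Area Theorem]\label{lem:area}
Choose $q$ uniformly in $[a/2,1/2]$ and $v$ uniformly in $I$. Given $q$, let $\ve'$ have independent Bernoulli$(q)$ entries. Then $\E\,D_v(\ve')\ge a$.
\end{lem}

\begin{proof}
Let $\varphi(q)$ be the mean of $\Delta(\ve')$ for fixed $q$. Differentiating in each coordinate gives $\varphi'(q)=\sum_{v\in I}\E[D_v(\ve')\,|\,q]$. Since $\Delta(\ve')\le|\ve'|$, we have $\varphi(a/2)\le a|I|/2$. By (P3), $\varphi(1/2)\ge a|I|$. So $\varphi'/|I|$ has integral at least $a/2$ over an interval of length at most $1/2$.
\end{proof}

Let $\vy=\vc+\ve$ be the output of the $\mathrm{BSC}(p)$, where $p\le a/8$. A \emph{vote} for position $i$ is drawn as follows.
\begin{enumerate}
\item Choose $q$ and $v$ as in Lemma~\ref{lem:area}. Choose $\pi\in\Gamma$ uniformly subject to $\pi(v)=i$.
\item Flip each bit of $\vy$ independently with probability $(q-p)/(1-2p)$, and call the result $\vy'$. The total noise is now Bernoulli$(q)$.
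\item Return $D_v\big((y'_{\pi(j)})_{j\in I}\big)$.
\end{enumerate}
The decoder draws $N$ independent votes for each position. It outputs $0$ if their sum is positive, and $1$ otherwise.

\begin{thm}\label{thm:boost}
This decoder evaluates $\Delta$ at $2N^2$ words. Each of its output bits has error probability at most
\begin{equation}\label{eq:boost}
\frac{4|I|}{a^2N}+e^{-a^2N/8}.
\end{equation}
Moreover, let $\beta=a^3/2^{14}$. If $(\ln N)^{-1/3}\le p\le\beta$ and $N$ is large enough in terms of $a$, then the error probability is at most $e^{-\beta/p}$.
\end{thm}

The second statement uses the following tail bound, which is proved in Section~\ref{sec:proofs}.

\begin{lem}\label{lem:tail}
Let $F$ be a function of $N-1$ independent Bernoulli$(p)$ bits that is invariant under a transitive permutation group. Suppose its level-$k$ weight is at most $(4p/a)^k$ for every $k\ge1$. If $(\ln N)^{-1/3}\le p\le\beta$ and $N$ is large enough in terms of $a$, then $\Prob[|F-\E F|\ge a/2]\le\frac12e^{-\beta/p}$.
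\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
By~\eqref{eq:cov}, the mean of a vote for $i$, given $\ve$, equals $(-1)^{c_i}F(\ve)$, where $F$ does not depend on $\vc$ or on $e_i$. The function $F$ is invariant under the stabilizer of $i$ in $\Gamma$, which is transitive on the other positions. Lemma~\ref{lem:area} gives $\E F\ge a$. By Hoeffding's inequality, the error probability is at most
\begin{equation}\label{eq:hoeff}
\Prob[F\le a/2]+e^{-a^2N/8}.
\end{equation}

We now bound the Fourier weights of $F$. Take $\vc=\bm0$ and fix $(q,v,\pi)$. The vote is then a function of the Bernoulli$(q)$ bits $\vy'$, with values in $[-1,1]$. Let $\hat D(S)$ be its Fourier coefficients with respect to these bits. Given $e_j$, the standardized bit $(y'_j-q)/\sqrt{q(1-q)}$ has conditional mean $\rho_q\chi_j$, where
\[
\rho_q=\frac{1-2q}{1-2p}\sqrt{\frac{p(1-p)}{q(1-q)}},\qquad\rho_q^2\le\frac{2p}q\le\frac{4p}a .
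\]
Therefore $\hat F(S)=\E[\rho_q^{|S|}\hat D(S)]$, with the expectation over $(q,v,\pi)$.

The coefficient $\hat D(S)$ vanishes unless $S\subseteq\pi(I\setminus\{v\})$. For nonempty $S$, double transitivity shows that this has probability at most $(|I|-1)/(N-1)\le|I|/N$. The Cauchy--Schwarz inequality and Parseval's identity now give
\[
\sum_{|S|=k}\hat F(S)^2\le\frac{|I|}N\Big(\frac{4p}a\Big)^k\,\E\sum_{|S|=k}\hat D(S)^2\le\frac{|I|}N\Big(\frac{4p}a\Big)^k,\qquad k\ge1 .
\]
Since $4p/a\le1/2$, the variance of $F$ is at most $|I|/N$. Chebyshev's inequality in~\eqref{eq:hoeff} gives~\eqref{eq:boost}. The second statement follows from~\eqref{eq:hoeff} and Lemma~\ref{lem:tail}, because $e^{-\beta/p}=N^{-o(1)}$ in the stated range.
\end{proof}

\subsection{Decoding BCH Codes and Window Codes}

We may assume that $\gamma\le1/2$. In both proofs, $\Gamma$ is the affine group.

\begin{proof}[Proof of Theorem~\ref{thm:bch}]
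Apply Lemma~\ref{lem:alternant} with $k=\lceil\gamma m/2\rceil$ and $\delta=(1-R)/(2\lceil2/\gamma\rceil)$. It gives $N/u=\Theta(N^{\gamma/2}\log N)$. By Theorem~\ref{thm:main}, the code has a pseudo-distance whose margin $a$ depends only on $R$ and $\gamma$. It can be computed in time $2^{o(N^\gamma)}$. Part (a) is now Theorem~\ref{thm:boost} with $I=[N]$.

For part (b), the decoder first adds noise to make $p$ equal to $\beta/(2\ln\ln N)$. By part (a), it then obtains a word with at most $N/(\ln N)^2$ errors in expectation. Finally, it runs the Berlekamp--Massey algorithm. The rate is at most $R$, so $t\ge((1-R)N-1)/m$. By Markov's inequality, more than $t$ errors remain with probability $O(1/\log N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Choose $b$ so large that $\cW$ has rate at least $R$ for all large $m$. Take $I$, $k$, and $u$ from Lemma~\ref{lem:window}, so that $|I|/u=2^{L+2-k}=o(N^\gamma)$. By Theorem~\ref{thm:main}, the code $\cW_I$ has a pseudo-distance with a constant margin $a$, computable in time $2^{o(N^\gamma)}$. Let $p_0=a/8$. By~\eqref{eq:boost}, the bit-error probability is $O(2^{-k})$. Since $\cW\subseteq\BCH(\lfloor N/m^2\rfloor,m)$, the Berlekamp--Massey algorithm removes the remaining errors except with probability $O(m^22^{-k})=2^{-\Omega(\sqrt m)}$.
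\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Window Codes}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
The set $\cJ$ is closed under replacing ones by zeros. By Lucas's theorem, the span of the checks $\alpha^j$ with $j\in\cJ$ is therefore invariant under affine maps. The set $\cJ$ is also closed under rotating the digits, so this span is closed under squaring. Hence $\cW$ has redundancy at most $|\cJ|+N/m+1$.

To bound $|\cJ|$, let $j$ be uniform. Split the $m$ windows into $\lceil m/L\rceil$ groups, each contained in $2L$ consecutive digits. Suppose that some window in a group has at most $\omega$ ones. Then some partial sum of these $2L$ centered digits has absolute value at least $b\sqrt L/2$. By Kolmogorov's inequality, this has probability at most $2/b^2$. The rate bound follows.

Let $\cJ_0$ be the set of $j\in[N]$ whose top $L$ digits contain at most $\omega-k$ ones and whose next digit is zero. By the central limit theorem, $|\cJ_0|\ge\delta N$ for some $\delta=\delta(b)>0$ and all large $m$. If $j\in\cJ_0$ and $0\le j'\le2u$, then $j+j'$ has the same top $L$ digits as $j$.

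The indicator $\mathbf 1_I$ is a product of $k$ functions of the form $1+\mathrm{Tr}(a\alpha)$. So it is a linear combination of products of at most $k$ factors $\alpha^{2^l}$. Multiplying a monomial by $\alpha^{2^l}$ adds $2^l$ to its exponent with end-around carry. This changes only one zero digit to a one. Hence $\alpha^{j+j'}\mathbf 1_I$ is a linear combination of monomials with exponents in $\cJ$, and it is orthogonal to $\cW$. In other words, the restriction of $\alpha^j$ to $I$ is orthogonal to $(\cW_I)^{(2u)}$ for every $j\in\cJ_0$.

The set $\cJ_0$ is closed under replacing ones by zeros, so the span of its monomials is translation invariant. The restrictions of this span to the $2^k$ cosets of $I$ have equal dimensions. Each dimension is thus at least $|\cJ_0|/2^k\ge\delta|I|$.
\end{proof}

\subsection{Preliminary Results}

\begin{proof}[Proof of Lemma~\ref{lem:chains}]
Call a list $\vw,\vz\vw,\ldots,\vz^l\vw$ a \emph{chain}, and let $\cD=\cC^{(u)}$. For $l\ge1$, multiplication by $\vz$ maps $\cC^{(l)}/\cC^{(l-1)}$ onto $\cC^{(l+1)}/\cC^{(l)}$. So the dimensions of these quotients do not increase, and
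\[
n_0:=\dim\cD^{(1)}-\dim\cD\le N/u .
\]

Let $\cD_l=\{\vw:\vw,\vz\vw,\ldots,\vz^l\vw\in\cD\}$, so that $\dim\cD_0/\cD_1=n_0$. The intersection $\cD_\infty$ of these spaces is invariant under $\vz$. Since the $z_i$ are distinct, it consists of all vectors supported on some set of positions. It has a basis consisting of a single chain that starts at the indicator of that set.

Multiplication by $\vz$ maps $\cD_{l+1}/\cD_{l+2}$ injectively into $\cD_l/\cD_{l+1}$. Working downward in $l$, complete the image of the basis chosen at level $l+1$ to a basis at level $l$. As in the construction of the Jordan form, this gives $n_0$ chains that form a basis of $\cD/\cD_\infty$. So $\cD$ has a basis made of at most $n_0+1$ chains. Cutting them into pieces of length at most $u$ leaves at most $n_0+1+N/u\le3\lceil N/u\rceil$ chains. Every step is linear algebra in dimension $N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indep}]
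We reveal the words one position at a time. At each stage, let $\cK$ be the space of pairs $(g,\vv)$ such that $g=(g_1,\ldots,g_r)$ has degree less than $\sigma$, $\vv\in\cC^{(2u)}$, and
\begin{equation}\label{eq:reveal}
\sum_kg_k(z_i)\,y^{(k)}_i=v_i
\end{equation}
at all revealed positions $i$. It suffices to reach $\cK=0$.

First reveal an information set of $\cC^{(2u)}$. From then on $g$ determines $\vv$, so $\dim\cK\le r\sigma$. At least $\delta N\ge8r\sigma$ positions remain.

While $\cK\ne0$, choose a nonzero $(g,\vv)\in\cK$ and an unrevealed position $i$ with $g(z_i)\ne0$. Such a position exists as long as $\sigma$ positions remain, and hence for at least $4r\sigma$ steps. The bits at position $i$ are fresh, so~\eqref{eq:reveal} fails for this pair with probability at least $1/2$. When it fails, $\dim\cK$ drops. By Hoeffding's inequality, the probability that $\cK\ne0$ after $4r\sigma$ steps is at most $e^{-r\sigma/2}$.
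\end{proof}

\subsection{The Tail Bound}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
We use the replacement method of~\cite{MOO}. Put $\rho^2=4p/a$. Let $s$ be the largest even integer with $\rho\sqrt s\le a/32$, that is, with $s\le4\beta/p$. Then
\[
s\ge4,\qquad2\beta/p\le s\le1/p\le(\ln N)^{1/3}.
\]
Let $f$ be the part of the expansion of $F$ on levels $1$ through $s$. By Chebyshev's inequality,
\begin{equation}\label{eq:high}
\Prob[|F-\E F-f|\ge a/4]\le32\rho^{2s+2}/a^2\le4^{-s}.
\end{equation}

View $f$ as a multilinear polynomial in the $\chi_j$. Let $\tilde f$ be its value when they are replaced by independent standard Gaussians. Applying~\eqref{eq:hyp1} on each level gives
\[
\|\tilde f\|_s\le\sum_{k\ge1}(\rho\sqrt s)^k\le a/16 .
\]

To compare $f$ with $\tilde f$, replace one variable at a time. Both kinds of variable have $s$-norm at most $B=p^{-1/2}$. By~\eqref{eq:hyp2}, every multilinear polynomial $P$ of degree at most $s$ in a mixture of them satisfies $\|P\|_s\le\Lambda\|P\|_2$, where $\Lambda=(2/p)^s$.

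When variable $j$ is replaced, write the current polynomial as $U+\chi_jV$, where $U$ and $V$ do not involve that variable. Then $\|U\|_2\le1$. By transitivity,
\[
\|V\|_2^2=\sum_{S\ni j}\hat f(S)^2\le\frac s{N-1}\le1 .
\]
Expand $\E(U+\chi_jV)^s$ by the binomial theorem. The terms of order at most two in $\chi_j$ are unchanged by the replacement. By H\"older's inequality, the other terms change by at most
\[
\sum_{k=3}^s\binom sk2B^k\|U\|_s^{s-k}\|V\|_s^k\le2(2B\Lambda)^s\Big(\frac s{N-1}\Big)^{3/2}.
\]
We have $(2B\Lambda)^s=\exp(O(s^2\ln(1/p)))=N^{o(1)}$. Summing over $j$ therefore gives $\E f^s\le(a/16)^s+N^{-1/2+o(1)}$. Since $(4/a)^s=N^{o(1)}$, Markov's inequality yields
\[
\Prob[|f|\ge a/4]\le4^{-s}+N^{-1/2+o(1)}\le2\cdot4^{-s}
\]
for large $N$. Together with~\eqref{eq:high}, this shows that
\[
\Prob[|F-\E F|\ge a/2]\le3\cdot4^{-s}\le e^{-s}\le\tfrac12e^{-\beta/p}.\qedhere
\]
\end{proof}

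\end{document}
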